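\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\tM}{\widetilde{M}}

\title[Full exponential growth and spectral rigidity]{Full exponential growth forces spectral rigidity for negatively curved manifolds}
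\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set $E$ of free homotopy classes on a closed manifold is spectrally rigid if the marked length spectrum of a negatively curved metric is determined by its restriction to $E$. Cantrell proved that $E$ is spectrally rigid when its density, measured with a reference metric, decays more slowly than $T^{-1/2}$.

We prove, in every dimension, that $E$ is spectrally rigid unless its density decays exponentially. This threshold is optimal. The proof also shows that smooth negatively curved metrics with the same marked length spectrum have $C^\infty$ conjugate geodesic flows, and hence equal volumes. No pinching is assumed.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected manifold with fundamental group $G$. All Riemannian metrics in this paper are $C^\infty$. If $\gfr$ is a metric of negative sectional curvature on $M$, its marked length spectrum $\ell_\gfr:\conj(G)\to\R$ records the length of the closed geodesic in each conjugacy class. Burns and Katok \cite{BK} conjectured that $\ell_\gfr$ determines $\gfr$ up to isometry. This is a theorem of Otal \cite{Otal} and Croke \cite{Croke} in dimension two. For higher dimensions see \cite{Ham,GL}.

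One can ask how much of $\ell_\gfr$ is needed to recover the rest. A set $E\subset\conj(G)$ is \emph{spectrally rigid} if, for all negatively curved metrics $\gfr_1,\gfr_2$ on $M$, the equality $\ell_{\gfr_1}|_E=\ell_{\gfr_2}|_E$ implies $\ell_{\gfr_1}=\ell_{\gfr_2}$. Homology classes \cite{GRHab} and coamenable subgroups \cite{CR} give examples, and there are also arbitrarily sparse examples \cite{CanSparse}.

We are interested in criteria that involve only the size of $E$. Fix a negatively curved reference metric $\gfr$ and put
\[
E_\gfr(T)=\frac{\#\{[g]\in E:\ell_\gfr[g]<T\}}{\#\{[g]\in\conj(G):\ell_\gfr[g]<T\}}.
\]
Sawyer \cite{Saw} proved rigidity on surfaces when the complement of $E$ has subexponential growth, and Dilsavor and Marshall Reber \cite{DMR} proved it when $\limsup E_\gfr(T)>0$. Cantrell \cite{Can} recently weakened the hypothesis to $\limsup\sqrt T\,E_\gfr(T)=\infty$, and suggested that any polynomial could replace $\sqrt T$. In a different direction, Cantrell and Reyes \cite{CR} showed that $E$ distinguishes $\ell_{\gfr_1}$ from $\ell_{\gfr_2}$ if it has full exponential growth rate for both $\gfr_1$ and $\gfr_2$. Thus a set which has full growth rate for \emph{every} negatively curved metric is rigid. Their result leaves open the following question, raised in \cite[Section 1]{CanSparse}.

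\medskip
\textit{Is a set of conjugacy classes spectrally rigid as soon as it has full exponential growth rate for a single reference metric?}
\medskip

We show that it is.

\begin{theorem}\label{thm.main}
Let $(M,\gfr)$ be a closed negatively curved manifold with fundamental group $G$. If $E\subset\conj(G)$ satisfies
\[
\limsup_{T\to\infty}\frac1T\log E_\gfr(T)=0,
\]
then $E$ is spectrally rigid. This is optimal: for every $\delta>0$ there is a set $E'$ which is not spectrally rigid and has $\limsup_{T\to\infty}e^{\delta T}E'_\gfr(T)=\infty$.
\end{theorem}

The optimality was observed in \cite{CanSparse,Can}, and we include a proof for completeness. The theorem contrasts with the situation in Outer Space, where $T^{-1/2}$ is the true threshold \cite{Can}.

We deduce Theorem \ref{thm.main} from a non-concentration estimate for the difference of two length spectra. Here the counting may be done with any member of the set $\Dc_G$ of left-invariant hyperbolic pseudometrics on $G$ that are quasi-isometric to a word metric. We write $\ell_d$ for the stable translation length of $d\in\Dc_G$ and $v_d$ for its exponential growth rate.

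\begin{theorem}\label{thm.count}
Let $\gfr_1,\gfr_2$ be negatively curved metrics on $M$ with $\ell_{\gfr_1}\neq\ell_{\gfr_2}$, and let $d\in\Dc_G$. There are $C,\kappa>0$ such that
\begin{equation}\label{eq.main}
\#\{[g]\in\conj(G):\ell_d[g]<T,\ \ell_{\gfr_1}[g]-\ell_{\gfr_2}[g]\in J\}\le C|J|^\kappa e^{v_dT}
\end{equation}
for all $T>0$ and all intervals $J\subset\R$ with $e^{-T}\le|J|\le1$.
\end{theorem}

\begin{remark}
Consequently, in the first part of Theorem \ref{thm.main} the density may be measured with a word metric (use \cite{CK} to count all conjugacy classes). It is also enough that $|\ell_{\gfr_1}-\ell_{\gfr_2}|\le e^{-\delta\ell_\gfr}$ on $E$ for some $\delta>0$.
\end{remark}

What we actually prove is that, if \eqref{eq.main} fails, then the natural identification between the spaces of geodesics of $\gfr_1$ and $\gfr_2$ is a smooth symplectomorphism. Since \eqref{eq.main} certainly fails when $\ell_{\gfr_1}=\ell_{\gfr_2}$, we also obtain the following.

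\begin{theorem}\label{thm.smooth}
Let $\gfr_1,\gfr_2$ be negatively curved metrics on $M$ with $\ell_{\gfr_1}=\ell_{\gfr_2}$. Then their geodesic flows are conjugate by a $C^\infty$ diffeomorphism preserving the contact forms, and $\mathrm{Vol}(M,\gfr_1)=\mathrm{Vol}(M,\gfr_2)$.
\end{theorem}

Regularity of the conjugacy was proved by Feldman and Ornstein \cite{FO} for surfaces, and by Gogolev and Rodriguez Hertz \cite{GRH,GRH26} under bunching or pinching hypotheses. Hamenst\"adt \cite{Ham} proved equality of the volumes when one of the Anosov splittings is $C^1$.

Let us describe the proof. If \eqref{eq.main} fails, then on a set of pairs $(x,y)$ of boundary points of almost full dimension, the difference of the two Gromov products is extremely close to a function of $x$ plus a function of $y$. Formally, the $y$-derivative of a Gromov product is a smooth function of $x$ on a horosphere centred at $y$. Differentiating would therefore give \emph{matching functions} in the sense of \cite{GRH}. Gromov products are in general only H\"older, so we replace the derivative by a finite difference operator which acts as a derivation on polynomials in the jets of the Busemann functions. This gives approximate matching functions, and magnifying with the geodesic flow turns them into exact ones.

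Several ingredients are borrowed. The link between cross ratios and the symplectic form goes back to Otal \cite{OtalSymp} and Hamenst\"adt \cite{Ham}. Polynomial approximation of temporal distance functions appears in \cite{TZ,EPZ}. Lemma \ref{lem.der} is a quantitative Sard argument in the spirit of Yomdin \cite{YC}, and Lemma \ref{lem.zoom} is a finite-scale form of the dimension bound for mean porous sets \cite{KR}.

\subsection*{Organisation of the paper}
Section \ref{sec.prelim} contains background and two elementary lemmas. In Section \ref{sec.thick} we study large subsets of the boundary and produce them from a failure of \eqref{eq.main}. In Section \ref{sec.match} we construct matching functions and obtain the symplectomorphism. The three theorems are proved in Section \ref{sec.final}.

\section{Preliminaries}\label{sec.prelim}
Throughout, $\dim M=n+1$, and $\gfr_1,\gfr_2$ and $d\in\Dc_G$ are fixed. We refer to these three as `the metrics'. The letters $C,c$ denote positive constants which may change from line to line.

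\subsection{Coarse geometry}
Write $|g|=d(1,g)$, $v=v_d$, and $(\cdot|\cdot)$ for the Gromov product of $d$ at the identity. Members of $\Dc_G$ are roughly geodesic and satisfy the Morse lemma, and their Gromov products are comparable up to multiplicative and additive constants (see \cite[Section 2]{Can}).

If \eqref{eq.main} holds for $ad$, where $0<a<1$, then it holds for $d$ with exponent $a\kappa$, as one sees by enlarging $J$ to length $|J|^a$. After such a rescaling, by \cite{Coo} and \cite[Section 2]{BHM}, there are a metric $\varrho$ and a measure $\nu$ on $\partial G$ with
\begin{equation}\label{eq.ahlfors}
\varrho(x,y)\asymp e^{-(x|y)},\qquad \nu(B(x,r))\asymp r^{v}\ \ (0<r\le1),\qquad \#\{g:|g|\le T\}\asymp e^{vT}.
\end{equation}
Each $g\in G$ acts on $(\partial G,\varrho)$ with Lipschitz constant at most $Ce^{|g|}$.

Fix a point $o$ in the universal cover $\tM$. For $i=1,2$ let $d_i$ be the distance of $\gfr_i$ on $\tM$, and let $(\cdot|\cdot)_i$ be its Gromov product at $o$, extended continuously to $\tM\cup\partial G$. For some $\lambda>0$ the function $e^{-\lambda(\cdot|\cdot)_i}$ satisfies the triangle inequality \cite{NS}. Hence
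\begin{equation}\label{eq.strong}
|(x|y)_i-(x'|y)_i|\le Ce^{-\lambda((x|x')_i-(x|y)_i)}\quad\text{whenever }(x|x')_i\ge(x|y)_i+1 .
\end{equation}

\subsection{The space of geodesics}
\subsubsection{Busemann functions}
For $x\in\partial G$ let $b^i_x(p)=d_i(o,p)-2(x|p)_i$ be the Busemann function. By the stable manifold theorem \cite{HPS} these functions are smooth, and on a compact set they are bounded in every $C^r$ norm, uniformly in $x$. By \eqref{eq.strong} they depend H\"older continuously on $x$ in $C^0$. Interpolating between $C^0$ and $C^{2r}$, we find $\theta\in(0,1]$, \emph{independent of $r$}, such that
\begin{equation}\label{eq.holder}
\|b^i_x-b^i_{x'}\|_{C^r(K)}\le C_{r,K}\,\varrho(x,x')^\theta
\end{equation}
for all $r$ and all compact $K\subset\tM$.

Let $\Gc$ be the set of pairs $(x,y)$ of distinct points of $\partial G$. Identifying $(x,y)$ with the $\gfr_i$-geodesic from $y$ to $x$ identifies $\Gc$ with the orbit space $\Gc_i$ of the geodesic flow $\phi_i$ on the unit tangent bundle $S_i\tM$. This is a smooth manifold. If $\alpha_i$ is the contact form, then $d\alpha_i$ descends to a symplectic form $\omega_i$ on $\Gc_i$. We denote by
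\[
I:\Gc_1\to\Gc_2
\]
the equivariant homeomorphism given by the identity of $\Gc$. It is covered by a continuous equivariant map $\Pi:S_1\tM\to S_2\tM$. Namely, $\Pi(u)$ is tangent to the $\gfr_2$-geodesic with the same endpoints as $u$, at the point $d_2$-closest to the base point of $u$.

Put $\Theta_i(x,y)=-2(x|y)_i$. Along the $\gfr_i$-geodesic $(x,y)$ we have $b^i_x+b^i_y=\Theta_i(x,y)$, and the velocity is $\nabla b^i_y=-\nabla b^i_x$.

\subsubsection{Coordinates}
A \emph{frame} $w$ consists of a vector $w_1\in S_1\tM$, the vector $w_2=\Pi(w_1)$, and a $\gfr_i$-orthonormal basis of $w_i^\perp$ for $i=1,2$. The group $G$ acts cocompactly on the space of frames. We write $w^+,w^-$ for the forward and backward endpoints of $w$.

Let $\B$ be the closed unit ball of $\R^n$. Identify $w_i^\perp$ with $\R^n$ and define transversals $\Sigma^i_w:3\B\to\tM$ by $\Sigma^i_w(z)=\exp^{\gfr_i}(r_0z)$, where $r_0>0$ is a small constant. For $y$ near $w^-$, a $\gfr_i$-geodesic $(x,y)$ meets $\Sigma^i_w$ at most once, and transversally. We let $q_i(x,y)\in3\B$ be the coordinate of the intersection point and set $\beta^i_x=b^i_x\circ\Sigma^i_w$.

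For $(x,y)$ near $(w^+,w^-)$, negative curvature makes $\beta^i_x+\beta^i_y$ uniformly convex near $0$. Its critical point there is $q_i(x,y)$ and its critical value is $\Theta_i(x,y)$. We denote its Hessian at this point by $\sH_i(x,y)$. By \eqref{eq.holder}, the map $q_i$ is $\theta$-H\"older near $(w^+,w^-)$.

The functions $q=q_i(x,y)$ and $p=\nabla\beta^i_y(q)=-\nabla\beta^i_x(q)$ are smooth local coordinates on $\Gc_i$, in which $\omega_i=dp\wedge dq$. The sets $\{y=\mathrm{const}\}$ and $\{x=\mathrm{const}\}$ are the graphs of $\nabla\beta^i_y$ and $-\nabla\beta^i_x$. So they form two transverse continuous foliations with uniformly smooth Lagrangian leaves. If $\xi$ is tangent to the first foliation and $\zeta$ to the second, and we represent both by their $q$-components, then
\begin{equation}\label{eq.omega}
\omega_i(\xi,\zeta)=\langle\sH_i(x,y)\xi,\zeta\rangle .
\end{equation}
On the two leaves through $(x,y)$ the map $I$ is represented by
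\[
I^+_y:q_1(x',y)\mapsto q_2(x',y)\qquad\text{and}\qquad I^-_x:q_1(x,y')\mapsto q_2(x,y').
\]

\subsubsection{Magnification}
Let $\chi^i_w:3\B\to\partial G$ be the inverse of $q_i(\cdot,w^-)$. It is a homeomorphism onto a neighbourhood of $w^+$. For fixed $i$, the charts attached to frames with the same backward endpoint $y$ are smoothly compatible, since the transition maps are holonomies of the vector field $\nabla b^i_y$.

Fix a large $\tau>0$. Given $w$, let $w(0)=w$, and for $t=1,2,\dots$ let $w(t)$ be a frame over $\phi_1^{t\tau}w_1$. Put
\[
\psi^i_t=(\chi^i_{w(t-1)})^{-1}\circ\chi^i_{w(t)} .
\]
These maps fix $0$, and their derivatives at $0$ are given by unstable Jacobi fields followed backwards in time. We choose first $\tau$ large and then $r_0$ small. By cocompactness, the maps $\psi^i_t$ are then defined on $2\B$, are uniformly bounded in every $C^r$ norm, and satisfy
\begin{equation}\label{eq.contract}
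\Lambda^{-1}|z-z'|\le|\psi^i_t(z)-\psi^i_t(z')|\le e^{-1}|z-z'|
\end{equation}
for a constant $\Lambda>1$. There is $s_0\in(0,1)$ such that the maps $I_w=(\chi^2_w)^{-1}\circ\chi^1_w$ send $s_0\B$ into $\Lambda^{-1}\B$. They fix $0$, depend continuously on $w$, form an equicontinuous family, and satisfy
\begin{equation}\label{eq.renorm}
I_{w(t)}=(\psi^2_t)^{-1}\circ I_{w(t-1)}\circ\psi^1_t .
\end{equation}
Call $x\in\partial G$ \emph{transitive} if, whenever $w^+=x$, every tail of the sequence $\phi_1^{t\tau}w_1$ is dense modulo $G$. The geodesic flow is topologically mixing, so transitive points are dense in $\partial G$.

\subsection{Compositions of contractions}
Let $\mathbb D$ be a compact convex neighbourhood of $0$ in a Euclidean space. For a function $f$ we write $\|f\|_r=\max_{j\le r}\sup\|D^jf\|$ and $|j^kf|=\max_{j\le k}\|D^jf(0)\|$. For functions on $s\mathbb D$ we have the standard interpolation inequality
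\begin{equation}\label{eq.interp}
\|D^jf\|_0\le C\|f\|_0^{1-j/r}\big(\|D^rf\|_0+s^{-r}\|f\|_0\big)^{j/r}\qquad(0\le j\le r),
\end{equation}
where, by scaling, $C$ does not depend on $s$.

The next lemma says that if the magnifications of a function do not decay too fast, then most of them lie, after normalisation, in a compact family.

\begin{lemma}\label{lem.freq}
Let $1\le k<r$. Let $\psi_t:\mathbb D\to\mathbb D$ be maps with $\psi_t(0)=0$, $\|D\psi_t\|_0\le e^{-1}$ and $\|\psi_t\|_r\le C_0$. Let $f_0\in C^r(\mathbb D)$ and $f_t=f_{t-1}\circ\psi_t$, and suppose that $f_{t_*}\ne0$. Then
\[
\|f_t\|_r\le C|j^kf_t|\qquad\text{and}\qquad\|f_t\|_r\le C\|f_t\|_0
\]
for all $t\in\{0,\dots,t_*\}$, with at most
\[
\frac1k\Big(t_*+\log\frac{\|f_0\|_r}{\|f_{t_*}\|_r}\Big)+C
\]
exceptions. The constant $C$ depends only on $k,r,C_0$ and $\mathbb D$.
\end{lemma}

\begin{proof}
Taylor's theorem gives $\|f_{t+s}\|_0\le C(e^{-ks}\|f_t\|_r+|j^kf_t|)$ for $s\ge0$. The chain rule and \eqref{eq.interp} give the Lasota--Yorke inequality
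\begin{equation}\label{eq.LY}
\|D^rf_{t+1}\|_0\le e^{-r}\|D^rf_t\|_0+C\|f_t\|_{r-1}\le 2e^{-r}\|D^rf_t\|_0+C\|f_t\|_0 .
\end{equation}
As $2e^{-r}<e^{-k}$, iterating and summing a geometric series yields
\[
\|f_{t+s}\|_r\le C_1\big(e^{-ks}\|f_t\|_r+|j^kf_t|\big).
\]
Choose an integer $p\ge1$ with $e^p\ge2C_1$, so that $\|f_{t+s}\|_r\le e^p\|f_t\|_r$ for all $s\ge0$. Call $t$ bad if $|j^kf_t|\le e^{-kp}\|f_t\|_r$. For bad $t$ we have $\|f_{t+p}\|_r\le e^{p-kp}\|f_t\|_r$.

We may assume $t_*\ge p$. Let $b$ be the number of bad $t\le t_*-p$. Summing $\log(\|f_{t+p}\|_r/\|f_t\|_r)$ over $0\le t\le t_*-p$, we get
\[
p\big(\log\|f_{t_*}\|_r-\log\|f_0\|_r-2p\big)\le pt_*-kpb .
\]
This is the required bound on the number of bad times. At all other times the first inequality of the lemma holds, and the second follows from it by \eqref{eq.interp}.
\end{proof}

\subsection{Semialgebraic geometry}
We use the following standard facts \cite{vdD,BPR}. Sets defined by first order formulas over the ordered field $\R$ are semialgebraic. A semialgebraic map has a semialgebraic section over its image. A semialgebraic function on an open set is $C^1$ outside a closed null set, and is piecewise monotone on each line. In each of these statements the complexity of the output (the number and degrees of the polynomials, or the number of monotone pieces) is bounded in terms of that of the input, independently of the coefficients. Finally, $s$ polynomials of bounded degree in $k$ variables realise $O(s^k)$ sign patterns.

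The following lemma is our substitute for differentiation. Let $\pi:\R^D\to\R^n$ be the projection to the first $n$ coordinates, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\R^n$.

\begin{lemma}\label{lem.der}
Given $D\ge n$ and $m\ge1$ there is $C>0$ with the following property. Let $Z\subset\R^D$ be finite and non-empty, and let $\rho>0$. Suppose that there is no non-zero polynomial of degree at most $C$ whose zero set passes within distance $\rho$ of every point of $\pi(Z)$. Then there are a point $z\in Z$, vectors $\dot z_1,\dots,\dot z_n\in\R^D$ with $\pi\dot z_l=\mathbf e_l$, and functionals
\[
\sD_lf=\sum_{z'\in Z}c_{l,z'}f(z'),\qquad\sum_{z'\in Z}|c_{l,z'}|\le C/\rho,
\]
such that $\sD_lP=dP_z(\dot z_l)$ for every polynomial $P$ on $\R^D$ of degree at most $m$.
\end{lemma}

\begin{proof}
Let $V$ be the space of these polynomials. Among the evaluation functionals at points of $Z$, choose a basis of their span whose determinant has maximal absolute value. Let $z_1,\dots,z_p$ be the corresponding points, so that $p\le\dim V$. For $a\in\R^p$ write $z(a)=\sum a_jz_j$, and define
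\begin{align*}
S&=\Big\{a\in[-1,1]^p:\ P(z(a))=\sum a_jP(z_j)\text{ for all }P\in V\Big\},\\
T_a&=\Big\{c\in\R^p:\ dP_{z(a)}(z(c))=\sum c_jP(z_j)\text{ for all }P\in V\Big\}.
\end{align*}
By Cramer's rule, and because $V$ contains the coordinate functions, every point of $Z$ equals $z(a)$ for some $a\in S$.

Given $R>0$, call $a\in S$ good if for each $l$ there is $c\in T_a$ with $\pi z(c)=\mathbf e_l$ and $\sum|c_j|\le R$. Let $U$ be the set of points $\pi z(a)$ with $a\in S$ not good. Choose a semialgebraic map $\sigma:U\to S$ such that $\pi z(\sigma(u))=u$ and $\sigma(u)$ is never good. The complexities of $U$ and $\sigma$ are bounded in terms of $D$ and $m$.

Suppose that $U$ contains an open cube of side $s$. At a point where $\sigma$ is $C^1$, differentiating the equations of $S$ gives $\partial_l\sigma\in T_\sigma$, and also $\pi z(\partial_l\sigma)=\mathbf e_l$. Hence $\sum_{l,j}|\partial_l\sigma_j|>R$ almost everywhere on the cube. On the other hand $|\sigma_j|\le1$, and $\sigma_j$ has boundedly many monotone pieces on each line. Integrating over the cube gives $Rs^n\le Cs^{n-1}$. Thus, for $R=C'/\rho$ with $C'$ large, $U$ contains no ball of radius $\rho$.

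Let $Q$ be the product of the non-zero polynomials in a description of $U$. A ball which meets $U$ and misses $\{Q=0\}$ is contained in $U$, so every point of $U$ is within $\rho$ of $\{Q=0\}$. As $\deg Q$ is bounded, the hypothesis provides $z\in Z$ with $\pi z\notin U$. Then $z=z(a)$ with $a$ good, which is the assertion.
\end{proof}

\section{Thick subsets of the boundary}\label{sec.thick}
In this section and the next, $\eps$ runs through a sequence tending to $0$, and
\[
L=\log(1/\eps).
\]
Sets, points and functions may depend on $\eps$. We pass to subsequences freely, and inequalities are asserted for small $\eps$. Multiplicative constants may depend on any parameter which is fixed as $\eps\to0$. By contrast, it will be important to track what the \emph{exponents} of $\eps$ depend on.

\begin{definition}
Let $A\ge1$. A set $X\subset\partial G$ is \emph{$A$-thick} if it is $\eps^{2A}$-separated, has diameter at most $2\eps^A$, and satisfies $\#X\ge\eps^{-Av+o(1)}$.

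An \emph{$A$-configuration} $(X,y,w)$ consists of an $A$-thick set $X$, a point $y\in\partial G$ and a frame $w$ which stays in a compact set, such that $X\times\{y\}$ lies within distance $o(1)$ of $(w^+,w^-)$. The coordinates $q_i$ are then taken with respect to $w$.
\end{definition}

By \eqref{eq.ahlfors} an $A$-thick set has $O(\eps^{-Av})$ points. Any subset of relative size $\eps^{o(1)}$ is again $A$-thick. We first show that a thick set looks dense under many magnifications.

\begin{lemma}\label{lem.zoom}
There is $\Gamma=\Gamma(A)\ge1$, depending only on $A$ and the metrics, with the following property. Put $t_*=\lfloor\Gamma L\rfloor$. For every $A$-configuration $(X,y,w)$ there are a frame $w'$ at distance $o(1)$ from $w$, with $w'^+\in X$ and $w'^-=y$, and a set $\Tc\subset\{0,\dots,t_*\}$ with $\#\Tc\ge L/\Gamma$, such that
\[
X_t=\{z\in\B:\chi^1_{w'(t)}(z)\in X\}
\]
is $o(1)$-dense in $\B$, uniformly for $t\in\Tc$.
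\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. For an integer $s\in[AL,2AL]$ let
\[
D_s=\{z\in\partial G:\eta e^{-s}\le\varrho(z,X)\le e^{-s}\},
\]
and let $\Nc_s$ be a maximal $e^{-s}$-separated subset of $D_s$. Call $s$ a \emph{hole} for $x\in X$ if the closed ball $B(x,e^{-s})$ meets $D_s$. Let $N(x)$ be the number of holes for $x$.

Consider the balls $B(z,\eta e^{-s}/2)$ with $z\in\Nc_s$. For fixed $s$ they are disjoint, and their points are at distance between $\eta e^{-s}/2$ and $2e^{-s}$ from $X$. So, as $s$ varies, their overlap is bounded in terms of $\eta$. By \eqref{eq.ahlfors} there is $K=K(\eta)$ such that, for all $z_0\in\partial G$ and $s'\ge AL$,
\begin{equation}\label{eq.carleson}
\sum_{s\ge s'}e^{-vs}\,\#\big(\Nc_s\cap B(z_0,4e^{-s'})\big)\le Ke^{-vs'} .
\end{equation}
If $s_1<\dots<s_l$ are holes for $x$, choose $z_j\in\Nc_{s_j}$ within $2e^{-s_j}$ of $x$. Then $\varrho(z_j,z_{j+1})\le4e^{-s_j}$, and $z_1$ lies within $4\eps^A$ of a fixed point of $X$. A given chain $(s_j,z_j)_{j\le l}$ arises from at most $Ce^{-vs_l}\eps^{-2Av}$ points $x$. Applying \eqref{eq.carleson} $l$ times gives
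\[
\sum_{x\in X}\binom{N(x)}l\le CK^l\eps^{-Av}\quad(l\ge0),\qquad\text{so}\qquad\sum_{x\in X}\Big(1+\frac1{2K}\Big)^{N(x)}\le2C\eps^{-Av}.
\]
As $X$ is thick, some $x\in X$ has $N(x)=o(L)$. This remains true if $\eta$ tends to $0$ sufficiently slowly with $\eps$. Fix such $\eta$ and $x$, and a frame $w'$ at distance $o(1)$ from $w$ with endpoints $(x,y)$.

Choose $\gamma_t\in G$ so that the frames $\gamma_t^{-1}w'(t)$ lie in a fixed compact set. The geodesics from $y$ through $\Sigma^1_{w'(t)}(\B)$ pass within bounded distance of $o$ and then of $\gamma_to$. Hence $\chi^1_{w'(t)}(\B)\subset B(x,e^{-s(t)})$, where $s(t)=\lfloor|\gamma_t|-C\rfloor$ for a suitable $C$. The map $\gamma_t^{-1}$ is $Ce^{s(t)}$-Lipschitz, and the charts $\gamma_t^{-1}\chi^1_{w'(t)}$ lie in a compact family. So for each $\delta\in(0,1)$ there is $c(\delta)>0$ such that
\[
\chi^1_{w'(t)}(z+\delta\B)\supset B\big(\chi^1_{w'(t)}(z),c(\delta)e^{-s(t)}\big)\qquad(z\in\B).
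\]
Let $\Tc$ be the set of $t$ for which $s(t)$ lies in $[AL,2AL]$ and is not a hole for $x$. Since $\eta\to0$, the two inclusions show that $X_t$ is $o(1)$-dense for $t\in\Tc$.

By the Morse lemma, $t\mapsto s(t)$ is a quasi-isometric embedding whose multiplicative constant depends only on the metrics. Thus $s(t)\in[AL,2AL]$ for at least $cAL$ values of $t$, all at most $CAL$, and only $o(L)$ of these values give holes.
\end{proof}

In the situation of the lemma, let $\psi^i_t$ be the contractions along the orbit of $w'$, and put
\[
\Phi^i_t(z)=q_i\big(\chi^i_{w'(t)}(z),y\big),\qquad\text{so that}\qquad\Phi^i_t=\Phi^i_0\circ\psi^i_1\circ\dots\circ\psi^i_t .
\]
As $w'$ approaches $w$, the map $\Phi^i_0$ tends to the identity in $C^\infty(2\B)$. Set
\[
\Gamma'=\Gamma'(A)=\Gamma\log\Lambda+1 .
\]
By \eqref{eq.contract},
\begin{equation}\label{eq.lower}
|\Phi^i_t(z)-\Phi^i_t(z')|\ge\tfrac12\,\eps^{\Gamma'-1}|z-z'|\qquad(t\le t_*).
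\end{equation}

\begin{lemma}\label{lem.nonconc}
Let $(X,y,w)$ be an $A$-configuration.
\begin{enumerate}[(a)]
\item If $Q$ is a non-zero polynomial on $\R^n$ of bounded degree, then some point of $q_1(X,y)$ is at distance more than $\eps^{\Gamma'}$ from $\{Q=0\}$.
\item Let $K>0$, and let $f\in C^\infty(3\B)$ satisfy $\|f\|_r=O(\eps^{-K})$ for each $r$. If $|\nabla f|\ge\eps^K$ on $q_1(X,y)$, then $|f|>\eps^{K+\Gamma'}$ at some point of $q_1(X,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) let $f=Q$, normalised to have supremum norm $1$ on $3\B$. In both cases let $f_t=f\circ\Phi^1_t$ on $\B$. By \eqref{eq.lower} we have $\|f_{t_*}\|_0\ge c\eps^{\Gamma'\deg Q}$ in case (a), and $\|f_{t_*}\|_1\ge|\nabla f_{t_*}(0)|\ge\frac12\eps^{K+\Gamma'-1}$ in case (b). Hence
\[
\log(\|f_0\|_r/\|f_{t_*}\|_r)\le K'L+O(1)
\]
for each $r\ge1$, with $K'$ independent of $r$.

Apply Lemma \ref{lem.freq} with $k>\Gamma(\Gamma+K')$ and $r=k+1$. There are fewer than $L/\Gamma$ exceptional times, so $\|f_t\|_1\le C\|f_t\|_0$ for some $t\in\Tc$. Since $X_t$ is $o(1)$-dense, there is a ball $U\subset\B$ of radius at least $c$, centred at a point $z\in X_t$, on which $|f_t|\ge\frac12\|f_t\|_0$.

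The point $\Phi^1_t(z)$ belongs to $q_1(X,y)$. By \eqref{eq.lower}, $\Phi^1_t(U)$ contains the ball of radius $c\eps^{\Gamma'-1}$ about it, which proves (a). For (b), note that $|f_t(z)|\ge c\|f_t\|_1\ge c\|f_{t_*}\|_1\ge c\eps^{K+\Gamma'-1}$.
\end{proof}

We now produce thick sets. We say that \emph{\eqref{eq.main} fails} if there are no $C,\kappa>0$ for which it holds throughout the stated range of $T$ and $J$.

\begin{proposition}\label{prop.split}
Suppose that \eqref{eq.main} fails, and let $A\ge1$. Along some sequence $\eps\to0$ there are an $A$-thick set $X$, a $1$-thick set $Y$ with $\varrho(X,Y)\ge c$, a set $\Ec\subset X\times Y$ with $\#\Ec\ge\eps^{o(1)}\#X\,\#Y$, and functions $u:X\to\R$, $u':Y\to\R$, such that for every $N$
\begin{equation}\label{eq.split}
\Theta_1(x,y)-\Theta_2(x,y)=u(x)+u'(y)+O(\eps^N)\qquad\text{for }(x,y)\in\Ec .
\end{equation}
\end{proposition}

\begin{proof}
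Represent each non-trivial conjugacy class by an element $g$ whose $\gfr_1$-axis passes within bounded distance of $o$. By the Morse lemma $|g|\le\ell_d[g]+C$, and the attracting and repelling fixed points of $g$ satisfy $\varrho(g^+,g^-)\ge c$.

For each integer $j\ge1$ there are $T$ and $J$ for which the count in \eqref{eq.main} exceeds $j|J|^{1/j}e^{vT}$. The count is at most $Ce^{vT}$, so $|J|^{1/j}\to0$. Put $\eps=|J|^{1/\sqrt j}$. Then $\eps\to0$ and $L\le T/\sqrt j$. Both $|J|$ and $e^{-cT}$ are $O(\eps^N)$ for every $N$, while the count is at least $\eps^{o(1)}e^{vT}$. By \eqref{eq.ahlfors} there is $R\ge T/2$ such that at least $\eps^{o(1)}e^{vR}$ of the counted representatives have $R\le|g|<R+1$.

Cutting a rough geodesic from $1$ to $g$, write each of these as $g=ahb^{-1}$ with
\[
|a|=2AL+O(1),\qquad|b|=2L+O(1),\qquad|h|=R-(2A+2)L+O(1).
\]
By \eqref{eq.ahlfors}, some $h$ occurs for at least $\eps^{-(2A+2)v+o(1)}$ pairs $(a,b)$. We keep only these elements. For each $a$ that occurs, let $x(a)$ be the attracting fixed point of one element with first factor $a$. Define $y(b)$ in the same way using repelling fixed points. For every remaining $g=ahb^{-1}$, the points $g^+$ and $g^-$ are within $O(e^{-cT})$ of $x(a)$ and $y(b)$ respectively.

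We have $\ell_{\gfr_i}[g]=b^i_{g^+}(g^{-1}o)=d_i(o,go)-2(g^+|g^{-1}o)_i$. So \eqref{eq.strong} gives
\[
\ell_{\gfr_i}[g]=d_i(o,go)+\Theta_i(x(a),y(b))+O(e^{-cT}).
\]
Moreover $(ho|hb^{-1}o)_i\ge cT$ and $(ho|a^{-1}o)_i=o(T)$. By \eqref{eq.strong} again, $(ho|a^{-1}o)_i$ and $(hb^{-1}o|a^{-1}o)_i$ differ by $O(e^{-cT})$. That is,
\[
d_i(o,go)=d_i(o,aho)+d_i(o,hb^{-1}o)-d_i(o,ho)+O(e^{-cT}).
\]
Since $\ell_{\gfr_1}[g]-\ell_{\gfr_2}[g]\in J$, it follows that $(\Theta_1-\Theta_2)(x(a),y(b))$ is a function of $a$ plus a function of $b$, up to $O(|J|+e^{-cT})$.

If $\varrho(x(a),x(a'))\le\eps^{2A}$ then $d(a,a')\le C$. So the elements $a$ can be divided into boundedly many classes, on each of which $a\mapsto x(a)$ is injective with $\eps^{2A}$-separated image. Refine these classes using a cover of $\partial G$ by $O(\eps^{-Av})$ balls of radius $\eps^A$. Do the same for the elements $b$, with $1$ in place of $A$. Some pair of classes contains at least $\eps^{-(A+1)v+o(1)}$ of the pairs $(a,b)$. Let $X$, $Y$ and $\Ec$ be the images of these two classes and of these pairs. As $\#X=O(\eps^{-Av})$ and $\#Y=O(\eps^{-v})$, both sets are thick and $\Ec$ has the required size.
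\end{proof}

\section{Matching functions}\label{sec.match}
Throughout this section we assume that \eqref{eq.main} fails. Our goal is to show that $I$ is a smooth symplectomorphism. We fix
\[
A_0=\Gamma'(1),\qquad A=(A_0+1)/\theta,\qquad\Gamma=\Gamma(A),\qquad\Gamma'=\Gamma'(A).
\]
These numbers depend only on the metrics. The point of the next proposition is that the precision $N$ can be increased without changing them.

\begin{proposition}\label{prop.match}
For every $N\ge1$ there are an $A$-configuration $(X,y,w)$ and polynomial maps $\Psi_i=(\Psi_i^1,\dots,\Psi_i^n):\R^n\to\R^n$, $i=1,2$, of bounded degree and with coefficients $O(\eps^{-A_0})$, such that the following holds uniformly for $x\in X$. Write $q_i=q_i(x,y)$ and $\zeta_i^l=-\sH_i(x,y)^{-1}\nabla\Psi^l_i(q_i)$. Then
\begin{enumerate}[(i)]
\item $\Psi_1(q_1)=\Psi_2(q_2)+O(\eps^N)$;
\item $\zeta_1^l=\mathbf e_l+O(\eps)$;
\item if $I$ is smooth, then $\zeta^l_2=DI^-_x(q_1)\,\zeta^l_1+O(\eps^N)$.
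\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_0$, $Y$ and $\Ec\subset X_0\times Y$ be given by Proposition \ref{prop.split}. Choose $x_0\in X_0$, $y_0\in Y$ and a frame $w$ in a fixed compact set with endpoints $(x_0,y_0)$. Fix $m$ with $\theta(m-1)\ge N+A_0$. Let $\Pc$ be the space of polynomials of degree at most $m$ on $\R^n$, and let $\bar\beta^i_{y'}\in\Pc$ be the Taylor polynomial of $\beta^i_{y'}$ at $0$. Consider the injective map
\[
\mathbf z:Y\to\R^n\times\Pc\times\Pc,\qquad\mathbf z(y')=\big(q_1(x_0,y'),\bar\beta^1_{y'},\bar\beta^2_{y'}\big).
\]
By \eqref{eq.holder} its image has diameter $O(\eps^\theta)$. We will apply Lemma \ref{lem.der} to a subset of this image, with degree $m$ and $\rho=\eps^{A_0}$.

\medskip
\textit{Step 1: Choosing the points.}
For a non-zero polynomial $Q$ whose degree is at most the constant of Lemma \ref{lem.der}, let $Y_Q$ be the set of $y'\in Y$ such that $q_1(x_0,y')$ is within $\rho$ of $\{Q=0\}$. There is $\kappa>0$ such that $\#Y_Q\le\eps^\kappa\#Y$ for all such $Q$. Otherwise, along a subsequence, some $Y_Q$ would be $1$-thick. This contradicts Lemma \ref{lem.nonconc}(a), applied to $Y_Q$, the point $x_0$ and the frame $w$ with its direction reversed.

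The condition $y'\in Y_Q$ is a semialgebraic condition of bounded complexity on the coefficients of $Q$. By the bound on sign patterns, there are at most $\eps^{-C}$ distinct sets $Y_Q$. Hence the proportion of tuples in $Y^p$ whose entries all lie in a single $Y_Q$ is at most $\eps^{\kappa p-C}$. Fix $p$ so that this is at most $\eps$.

For $\mathbf y\in Y^p$ let $X(\mathbf y)$ be the set of $x\in X_0$ such that $(x,y')\in\Ec$ for every entry $y'$ of $\mathbf y$. Let $\delta=\eps^{o(1)}$ be the density of $\Ec$ in $X_0\times Y$. By Jensen's inequality, the average of $\#X(\mathbf y)/\#X_0$ is at least $\delta^p$. So a proportion at least $\delta^p/2>\eps$ of the tuples have $\#X(\mathbf y)\ge\frac12\delta^p\#X_0$. Choose one of them which is not contained in any $Y_Q$. Let $Y'$ be its set of entries and put $X=X(\mathbf y)$. Then $X$ is $A$-thick and $X\times Y'\subset\Ec$.

Lemma \ref{lem.der}, applied to $\mathbf z(Y')$, gives a point $y\in Y'$ and functionals $\sD_l$ of norm $O(\eps^{-A_0})$ acting on functions of $y'\in Y'$. They annihilate constants and satisfy $\sD_l[q_1(x_0,y')]=\mathbf e_l$. Define
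\[
\Psi^l_i=\sD_l[\bar\beta^i_{y'}]\in\Pc .
\]
Let $F$ be a function with bounded $C^{m+1}$ norm on a ball of fixed radius about $\bar\beta^i_{y_0}$ in $\Pc$. Expanding $F$ to order $m$ at $\bar\beta^i_y$ gives
\begin{equation}\label{eq.chain}
\sD_l[F(\bar\beta^i_{y'})]=dF_{\bar\beta^i_y}(\Psi^l_i)+O(\eps^{\theta(m+1)-A_0})=dF_{\bar\beta^i_y}(\Psi^l_i)+O(\eps^N).
\end{equation}

\medskip
\textit{Step 2: Differentiating the Gromov products.}
Let $x\in X$. For $P\in\Pc$ in a ball of fixed small radius about $\bar\beta^i_{y_0}$, the function $\beta^i_x+P$ is uniformly convex near $0$ and has a unique critical point $\sq^i_x(P)$ there. Let $\sm^i_x(P)$ be the critical value. By the implicit function theorem, $\sq^i_x$ and $\sm^i_x$ are smooth in $P$, with bounds independent of $x$ and $\eps$. Writing $\sq=\sq^i_x(P)$, their differentials are
\[
(d\sm^i_x)_P(\Psi)=\Psi(\sq),\qquad(d\sq^i_x)_P(\Psi)=-\big(D^2(\beta^i_x+P)(\sq)\big)^{-1}\nabla\Psi(\sq).
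\]
For $y'\in Y$, both $q_i(x,y')$ and $\sq^i_x(\bar\beta^i_{y'})$ are $O(\eps^\theta)$. On a ball of radius $O(\eps^\theta)$ about $0$, the $C^2$ norm of $\beta^i_{y'}-\bar\beta^i_{y'}$ is $O(\eps^{\theta(m-1)})=O(\eps^{N+A_0})$. So, up to errors $O(\eps^{N+A_0})$, the critical point of $\beta^i_x+\bar\beta^i_{y'}$ is $q_i(x,y')$, the critical value is $\Theta_i(x,y')$, and the Hessian at the critical point is $\sH_i(x,y')$. Now \eqref{eq.chain} gives
\begin{equation}\label{eq.diff}
\sD_l[\Theta_i(x,y')]=\Psi^l_i(q_i)+O(\eps^N),\qquad\sD_l[q_i(x,y')]=\zeta^l_i+O(\eps^N).
\end{equation}

Apply $\sD_l$ to \eqref{eq.split}. The term $u(x)$ disappears, and we get
\[
\Psi^l_1(q_1)-\Psi^l_2(q_2)=\sD_lu'+O(\eps^N).
\]
The number $\sD_lu'$ does not depend on $x$, and this identity shows that it is $O(\eps^{-A_0})$. Adding it to $\Psi^l_2$ proves (i).

For (ii), use \eqref{eq.diff} together with $|q_1(x,y')-q_1(x_0,y')|=O(\eps^{\theta A})=O(\eps^{A_0+1})$. For (iii), recall that $q_2(x,y')=I^-_x(q_1(x,y'))$, and compare \eqref{eq.diff} for $i=2$ with \eqref{eq.chain} for $F=I^-_x\circ\sq^1_x$.
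\end{proof}

We next magnify these functions to obtain exact matching functions. After magnification and normalisation the $n$ components of $\Psi_1$ may become dependent. To prevent this loss of rank, we magnify a large space of polynomials in them all at once.

\begin{lemma}\label{lem.local}
For every $r$ there is a frame $w_\infty$ such that $I_{w_\infty}$ is $C^r$ on a non-empty open set.
\end{lemma}

\begin{proof}
Put $\Gamma_1=A_0+\Gamma'+1$ and fix an integer $\Gamma_2>\Gamma(\Gamma+A_0+\Gamma_1)$. Let $P_1,\dots,P_\mu$ be the monomials on $\R^n$ of degrees $1,\dots,k$. Since $\mu\ge k^n/n!$, we can choose $k$ so that
\begin{equation}\label{eq.k}
\mu>4(k'+1)^{n-1},\qquad\text{where }k'=2\Gamma_2k .
\end{equation}
Put $K=\Gamma_2k\mu$. We may assume that $r>K+nk'$. Apply Proposition \ref{prop.match} with $N>(2A_0+\Gamma_1)k\mu$, and then apply Lemma \ref{lem.zoom} to the resulting configuration.

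\medskip
\textit{Step 1: Passing to a limit.}
Let $F^i_t=\Psi_i\circ\Phi^i_t-\Psi_i(\Phi^i_0(0))$, so that $F^i_t(0)=0$. For points $p_j=(z_j,z_j')\in\B\times\B$ define
\[
\Omega_t(p_1,\dots,p_\mu)=\det\Big(P_l(F^1_t(z_j))-P_l(F^2_t(z'_j))\Big)_{1\le l,j\le\mu}.
\]
Then $\Omega_t$ is the composition of $\Omega_{t-1}$ with the product of $\mu$ copies of $\psi^1_t\times\psi^2_t$, and $\|\Omega_0\|_{r+1}=O(\eps^{-A_0k\mu})$.

By Proposition \ref{prop.match}(ii), $D\Psi_1$ has bounded inverse at $\Phi^1_0(0)$. Also $D^2\Psi_1=O(\eps^{-A_0})$. By the inverse function theorem and \eqref{eq.lower}, $F^1_{t_*}(\B)$ contains $\eps^{\Gamma_1}\B$. Fix points $a_1,\dots,a_\mu\in\B$ with $\det(P_l(a_j))\ne0$. Evaluating $\Omega_{t_*}$ at points with $F^1_{t_*}(z_j)=\eps^{\Gamma_1}a_j$ and $z'_j=0$, we find
\begin{equation}\label{eq.det}
\|\Omega_t\|_0\ge\|\Omega_{t_*}\|_0\ge c\,\eps^{\Gamma_1k\mu}\qquad(t\le t_*).
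\end{equation}
Apply Lemma \ref{lem.freq} with $K$ and $r+1$ in place of $k$ and $r$. The number of exceptional times is at most $(\Gamma+A_0+\Gamma_1)L/\Gamma_2+O(1)$, which is less than $L/\Gamma$. So there is $t\in\Tc$ with
\[
\|\Omega_t\|_{r+1}\le C|j^K\Omega_t|\qquad\text{and}\qquad\|\Omega_t\|_{r+1}\le C\|\Omega_t\|_0 .
\]

Let $|\Omega_t|$ attain its maximum at $p^*=(p_1^*,\dots,p^*_\mu)$. Define functions on $\B\times\B$ by
\[
\varphi_l(p)=\Omega_t(p^*_1,\dots,p^*_{l-1},p,p^*_{l+1},\dots,p^*_\mu)/\Omega_t(p^*).
\]
They are bounded in $C^{r+1}$. By Cramer's rule, $\det(\varphi_l(p_j))=\Omega_t(p_1,\dots,p_\mu)/\Omega_t(p^*)$, and the $K$-jet of this function at $0$ is bounded away from zero.

By \eqref{eq.det}, each $\varphi_l$ is a linear combination of the functions $P_j(F^1_t(z))-P_j(F^2_t(z'))$ with coefficients $O(\eps^{-(A_0+\Gamma_1)k\mu})$. If $z\in X_t\cap s_0\B$ and $z'=I_{w'(t)}(z)$, then $F^1_t(z)-F^2_t(z')=O(\eps^N)$ by Proposition \ref{prop.match}(i). Our choice of $N$ then gives $\varphi_l(z,z')=o(1)$.

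Pass to a subsequence along which $w'(t)$ converges modulo $G$ to a frame $w_\infty$, and each $\varphi_l$ converges in $C^r$. Let $W$ be the span of the limits. Since $X_t$ becomes dense, every element of $W$ has the form $f(z)-f'(z')$, where $f,f'\in C^r(\B)$ vanish at $0$ and
\begin{equation}\label{eq.exact}
f=f'\circ I_{w_\infty}\quad\text{on }s_0\B .
\end{equation}
Moreover $\dim W=\mu$, and for any basis $(\varphi_l)$ of $W$ the function $\det(\varphi_l(p_j))$ has non-zero $K$-jet at $0$.

\medskip
\textit{Step 2: The limit has full rank.}
If $\mu'$ members of a basis of $W$ have zero $k'$-jet at $0$, then this determinant vanishes to order at least $\mu'(k'+1)$. So $\mu'\le K/(k'+1)<\mu/2$, and the $k'$-jets of elements of $W$ form a space of dimension more than $\mu/2$. Therefore the $k'$-jets of either the functions $f$ or the functions $f'$ form a space of dimension more than $\mu/4$.

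Order the monomials by degree and then lexicographically. The initial exponent of a non-zero jet is the exponent of the least monomial occurring in it. By Gaussian elimination, our space of jets has more than $\mu/4$ distinct initial exponents. A hyperplane contains at most $(k'+1)^{n-1}$ points of $\{0,\dots,k'\}^n$. So by \eqref{eq.k} we can choose functions $f_1,\dots,f_n$ on that side whose initial exponents $\mathbf a_1,\dots,\mathbf a_n$ are linearly independent. The least term in the Taylor expansion of $\det(z_j\partial_jf_l)$ is a non-zero multiple of
\[
\det(\mathbf a_1,\dots,\mathbf a_n)\,z^{\mathbf a_1+\dots+\mathbf a_n}.
\]
Hence $(f_1,\dots,f_n)$ is a local $C^r$ diffeomorphism at points arbitrarily close to $0$.

By \eqref{eq.exact}, either $I_{w_\infty}$ or its inverse is $C^r$ on a non-empty open set. In the second case the inverse is a $C^r$ homeomorphism between open subsets of $\R^n$. By Sard's theorem its derivative is invertible somewhere, so again $I_{w_\infty}$ is $C^r$ on a non-empty open set.
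\end{proof}

\begin{proposition}\label{prop.smooth}
The map $I:\Gc_1\to\Gc_2$ is $C^\infty$.
\end{proposition}

\begin{proof}
Take any $r$ with $2(\Lambda+1)e^{-r}\le1/2$. Transitive points are dense, and charts with the same backward endpoint are smoothly compatible. So Lemma \ref{lem.local} gives a frame $w$ such that $w^+$ is transitive and $I_w$ is $C^r$ near $0$. By \eqref{eq.contract} and \eqref{eq.renorm}, $I_{w(t)}$ is $C^r$ on all of $s_0\B$ for large $t$.

We take norms on $s\B$, with $s\le s_0$ to be chosen, and put $m_t=\|D^rI_{w(t)}\|_0$. Let $u=I_{w(t-1)}\circ\psi^1_t$. As in \eqref{eq.LY},
\[
\|D^ru\|_0\le2e^{-r}m_{t-1}+C_s .
\]
We estimate $I_{w(t)}=(\psi^2_t)^{-1}\circ u$ in the manner of Moser. By the chain rule, $m_t$ is at most $\Lambda\|D^ru\|_0$ plus boundedly many terms $C\|D^{j_1}u\|_0\cdots\|D^{j_l}u\|_0$, where $l\ge2$ and $j_1+\dots+j_l=r$. By \eqref{eq.interp}, each of these terms is at most
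\[
C\|u\|_0^{\,l-1}\big(\|D^ru\|_0+s^{-r}\|u\|_0\big),
\]
with $C$ independent of $s$. By equicontinuity, $\|u\|_0\to0$ as $s\to0$, uniformly in $t$. So for small $s$,
\[
m_t\le(\Lambda+1)\|D^ru\|_0+C_s\le\tfrac12m_{t-1}+C'_s .
\]
Thus $m_t$ is bounded for large $t$. These norms do not depend on the orthonormal bases in the frames, and $w^+$ is transitive. By the Arzel\`a--Ascoli theorem, the maps $I_{w'}$ are bounded in $C^{r-1}(s\B)$, uniformly over all frames $w'$.

Since $r$ is arbitrary, $I$ is smooth along the leaves $\{y=\mathrm{const}\}$. Its leafwise derivatives of all orders are locally bounded, and hence continuous. The flip $(x,y)\mapsto(y,x)$ is a diffeomorphism of each $\Gc_i$, so the same holds along the leaves $\{x=\mathrm{const}\}$. Journ\'e's theorem \cite{Jou} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. This proves the proposition.
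\end{proof}

\begin{proposition}\label{prop.symp}
We have $I^*\omega_2=\omega_1$.
\end{proposition}

\begin{proof}
Let $\omega=\omega_1-I^*\omega_2$. Its pullback to $S_1\tM$ is invariant under $G$ and under $\phi_1$. So there is $C_0$ such that its pointwise norm grows by a factor at most $e^{C_0s}$ along an orbit segment of length $s$. Put $K=A_0+C_0\tau\Gamma+1$, and apply Proposition \ref{prop.match} with $N=K+\Gamma'+1$.

By Proposition \ref{prop.smooth}, the functions $f_l=\Psi^l_1-\Psi^l_2\circ I^+_y$ are smooth on a fixed neighbourhood of $0$, with all $C^r$ norms $O(\eps^{-A_0})$. Extend them to $3\B$ using a fixed cutoff. They are $O(\eps^N)$ on $q_1(X,y)$. By Lemma \ref{lem.nonconc}(b), the set of $x\in X$ with $|\nabla f_l(q_1(x,y))|\ge\eps^K$ is not thick along any subsequence, so it has $o(\#X)$ elements. Remove these points for $l=1,\dots,n$, and call the remaining $A$-thick set $X'$.

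For $x\in X'$ and a unit vector $\xi\in\R^n$, Proposition \ref{prop.match}(iii) and \eqref{eq.omega} give
\[
\langle\nabla f_l(q_1),\xi\rangle=-\langle\sH_1\zeta^l_1,\xi\rangle+\langle\sH_2\zeta^l_2,DI^+_y\xi\rangle=-\omega_{(x,y)}(\xi,\zeta^l_1)+O(\eps^N).
\]
Now $\zeta^l_1=\mathbf e_l+O(\eps)$, and $\omega$ vanishes on the leaves of both foliations. Hence $|\omega_{(x,y)}|=O(\eps^K)$ for all $x\in X'$.

Apply Lemma \ref{lem.zoom} to $(X',y,w)$ and take $t\in\Tc$. For $z\in X'_t$, the geodesic from $y$ through $\Sigma^1_{w'(t)}(z)$ reaches this point at most $\tau\Gamma L+O(1)$ units of time after crossing $\Sigma^1_w$. So the pullback of $\omega$ has norm $O(\eps)$ at its tangent vector there. Let $w'(t)$ converge modulo $G$ to $w_\infty$. Since $X'_t$ becomes dense, $\omega$ vanishes at $(x,w_\infty^-)$ for every $x\in\chi^1_{w_\infty}(\B)$. One of these points $x$ is transitive, so $\omega=0$ by invariance and continuity.
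\end{proof}

\section{Spectrally rigid sets for negatively curved manifolds}\label{sec.final}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm.count}]
Suppose that \eqref{eq.main} fails. We show that $\ell_{\gfr_1}=\ell_{\gfr_2}$. By Proposition \ref{prop.smooth}, $I$ is smooth. The closest point projection depends smoothly on the point and on the geodesic, so $\Pi$ is smooth too. By Proposition \ref{prop.symp}, the $1$-form
\[
\sigma=\alpha_1-\Pi^*\alpha_2
\]
is closed. It descends to $S_1M$, and its integral over the closed orbit in the class $[g]$ is $\ell_{\gfr_1}[g]-\ell_{\gfr_2}[g]$.

The projection $H_1(S_1M;\R)\to H_1(M;\R)$ is an isomorphism. For $n\ge2$ this holds because the fibre is simply connected, and for $n=1$ because the Euler characteristic of $M$ is non-zero. Therefore $g\mapsto\ell_{\gfr_1}[g]-\ell_{\gfr_2}[g]$ is a homomorphism $G\to\R$, which records all the periods of $\sigma$. It is invariant under $g\mapsto g^{-1}$, so it vanishes.
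\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.smooth}]
Let $d$ be the orbit metric of $\gfr_1$. The number of classes with $\ell_d<T$ is asymptotic to $e^{v_dT}/(v_dT)$ by \cite{Mar}. Taking $J=[0,e^{-T}]$, we see that \eqref{eq.main} fails. By the preceding proof, $\sigma=du$ for a smooth $G$-invariant function $u$.

The equivariant map $\Pi'(\xi)=\phi_2^{u(\xi)}\Pi(\xi)$ covers the bijection $I$ and satisfies $\Pi'^*\alpha_2=\Pi^*\alpha_2+du=\alpha_1$. So it sends orbits to orbits at unit speed, and it is a bijection conjugating the flows. It preserves the volume forms $\alpha_i\wedge(d\alpha_i)^n$, so it is a diffeomorphism. The total mass of $\alpha_i\wedge(d\alpha_i)^n$ on $S_iM$ is a dimensional constant times $\mathrm{Vol}(M,\gfr_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Suppose that $\ell_{\gfr_1}$ and $\ell_{\gfr_2}$ agree on $E$ but are not equal. Apply Theorem \ref{thm.count} to the orbit metric of $\gfr$, with $J=[0,e^{-T}]$. Together with \cite{Mar} this gives $E_\gfr(T)=O(Te^{-\kappa T})$, contrary to the hypothesis. Optimality is the content of the next proposition.
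\end{proof}

The following example, the closed geodesics which avoid a small ball, is taken from \cite[Section 1]{CanSparse}.

\begin{proposition}
Let $h$ be the topological entropy of the geodesic flow of $\gfr$. For every $\delta>0$ there is a set $E'\subset\conj(G)$ which is not spectrally rigid and satisfies
\[
\limsup_{T\to\infty}\frac1T\log\#\{[g]\in E':\ell_\gfr[g]<T\}>h-\delta .
\]
\end{proposition}

\begin{proof}
After rescaling $\gfr$, we may assume that \eqref{eq.ahlfors} holds for its orbit metric, with $v=h$. Fix $p\in M$ which is not the image of $o$. For a lift $\tilde p$ of $p$, let $|\tilde p|$ be its distance from $o$, and let $\xi(\tilde p)$ be the endpoint of the ray from $o$ through $\tilde p$.

Let $R$ be large. We construct nested families of closed balls in $\partial G$, starting from a single ball of generation $1$. The balls of generation $j$ have radius $e^{-jR}$ and $3e^{-jR}$-separated centres. By \eqref{eq.ahlfors}, a ball $B(x,e^{-jR})$ of generation $j$ contains at least $ce^{hR}$ candidates for generation $j+1$.

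Consider the lifts with $(j-1)R\le|\tilde p|<jR$ and $\xi(\tilde p)\in B(x,2e^{-jR})$. They lie within bounded distance of the ray from $o$ to $x$, so there are $O(R)$ of them. Discard the $O(R)$ candidates whose centres are within $2e^{-(j+1)R}$ of one of these points $\xi(\tilde p)$.

Every point $x$ of the resulting Cantor set satisfies $\varrho(x,\xi(\tilde p))\ge e^{-2R-|\tilde p|}$ for all lifts $\tilde p$. Hence the ray from $o$ to $x$ stays at distance at least some $r=r(R)>0$ from all of them. There are at least $(ce^{hR}-CR)^{j-1}$ balls of generation $j$, and rays to distinct balls separate by time $jR+O(1)$. So the compact set of unit vectors whose forward geodesics avoid the open ball $B(p,r)$ has entropy at least $h-O(1/R)$. By the variational principle and the closing lemma, as in \cite{Kat}, the set $E'$ of closed geodesics avoiding $B(p,r/2)$ has upper growth rate at least $h-O(1/R)$.

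Let $f\ge0$ be a non-zero smooth function supported in $B(p,r/2)$, small enough in $C^2$ that $\gfr'=e^f\gfr$ is negatively curved. Then $\ell_{\gfr'}=\ell_\gfr$ on $E'$. Closed geodesics are dense, so some closed $\gfr$-geodesic meets $\{f>0\}$. It is the unique $\gfr$-shortest curve in its class, so $\ell_{\gfr'}>\ell_\gfr$ on that class. Thus $E'$ is not spectrally rigid.
\end{proof}

\end{document}
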